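\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{re}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\Rs}{\mathcal R}
\newcommand{\Hc}{\mathcal H_{\rm c}}
\newcommand{\TT}{\mathfrak T}
\newcommand{\PP}{\mathfrak P}
\newcommand{\wh}{\widehat}

\begin{document}
\title[Soliton resolution for arbitrary data]
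{Soliton resolution for the Benjamin--Ono equation with arbitrary data in the sharp well-posedness space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the Benjamin--Ono equation for every real datum in $H^s(\R)$, $s>-\frac12$, with no decay assumption. The solution splits in $H^s$ into a multisoliton of finite or infinite order and a dispersive wave whose phase is corrected by the primitive of the datum. For $s<0$, resolution was known only for integrable or weighted data. We characterize the data for which the radiation is a free wave, and show that they form a meagre set. We also prove that the soliton parameters and the radiation profile are global coordinates on $H^s(\R)$ for every $s>-\frac12$.

The main tool for the resolution is a dyadic product of unitary Toeplitz gauges, which removes the potential from the Lax operator down to the frequency $t^{-1/2}$ with a summable trace class error. The main tool for the inverse problem is a Gram identity between potentials with the same scattering data.
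\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This work concerns the long-time behavior of real solutions of the Benjamin--Ono (BO) equation
\begin{equation}\label{eq:BO}
 \partial_tu-\partial_x|D|u+\partial_x(u^2)=0,\qquad u(0)=u_0,\qquad (t,x)\in\R^2,
\end{equation}
where $D=-i\partial_x$. The equation was derived in \cite{Benjamin,Ono} as a model for long internal waves in deep water. Killip, Laurens and Vi\c san \cite{KLV} proved that it is globally well posed in $H^s(\R)$ for $s>-\frac12$. It is ill posed for $s<-\frac12$.

The soliton resolution conjecture predicts that solutions separate into solitons and radiation. Using G\'erard's explicit formula \cite{Gerard}, Gassot, G\'erard and Miller \cite{GGM} proved it for regular localized data. Gassot and G\'erard \cite{GG} treated infinite-order multisolitons, and Badreddine, Killip and Vi\c san \cite{BKV2} identified the limits of arbitrary $L^2$ solutions on moving windows.

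Two lines of work have since enlarged the class of data. Pan and Tian reached every $s>-\frac12$ under a decay hypothesis: first $\langle x\rangle^\beta u_0\in H^s$ with $\beta>\frac12$ \cite{PT1}, and then $u_0\in H^s\cap L^1$ \cite[Theorem~1.3]{PT2}. They also found a smooth solution whose radiation is not a free wave \cite[Theorem~1.11]{PT1}. Very recently, Frank and Read \cite{FR} dispensed with decay when $s\ge0$. They constructed an inverse scattering transform on $L^2(\R)$, and proved resolution with the radiation multiplied by $\exp(i\int_0^xu_0)$.

These results leave three questions. Does resolution hold for every datum in the whole range $s>-\frac12$? For exactly which data is the radiation free? Do the soliton parameters and the radiation profile parametrize the solutions below $L^2$? We answer all three.

\subsection{Main results}
Our conventions are those of \cite{PT2}. Thus $\wh f(\xi)=\int e^{-ix\xi}f\,dx$ and $\langle f,g\rangle=\int f\bar g$. The projection onto positive frequencies is $\Pi$, and $\Pi_-=1-\Pi$, $H^r_+=\Pi H^r$, $L^2_+=H^0_+$. Put $T_vf=\Pi(vf)$. For real $v\in H^s$, $s>-\frac12$, the Lax operator $L_v=D-T_v$ is defined on $L^2_+$ by its quadratic form. We also set
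$$
 \wh{X^*f}=i\partial_\xi\wh f,\qquad I_+f=\wh f(0+),\qquad
 \Dom X^*=\{f\in L^2_+:\wh f\in H^1(0,\infty)\}.
$$

Let $-a_1<-a_2<\cdots<0$ be the eigenvalues of $L_{u_0}$, with normalized eigenfunctions $\varphi_j$. The soliton parameters of $u_0$ are $p_j=-\langle X^*\varphi_j,\varphi_j\rangle$. They satisfy $\Ima p_j=(2a_j)^{-1}$, and the associated solitons are
$$
 R_{p_j}(x-2a_jt),\qquad R_{p_j}(x)=\frac{2\Ima p_j}{|x+p_j|^2}.
$$
Let $\PP$ be the set of empty, finite or infinite sequences $p=(p_j)$ in the upper half-plane for which $a_j=(2\Ima p_j)^{-1}$ is strictly decreasing and summable. For each $p\in\PP$ there is an $L^2$ solution $Q_p$ whose initial datum has parameters $p$ and satisfies $\|\Pi Q_p(0)\|_2^2=2\pi\sum a_j$. This is the multisoliton of \cite{Matsuno,Sun} in the finite case, and that of \cite[Theorem~1.1(ii) and Corollary~3.4]{PT2} in the infinite case. It is unique by \cite[Theorem~10.1]{FR}.

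The primitive $U(x)=\int_0^xu_0$ belongs to $H^{s+1}_{\rm loc}$ and is therefore continuous. Define the modified free propagator, which is unitary on each $H^r_+$, by
\begin{equation}\label{eq:M}
 \wh{\M_tw}(\xi)=e^{it\xi^2+iU(-2t\xi)}\,\wh w(\xi),\qquad\xi>0 .
\end{equation}

\begin{theorem}[Soliton resolution for arbitrary data]\label{thm:res}
Let $s>-\frac12$ and $u_0\in H^s(\R;\R)$. The soliton parameters $p$ of $u_0$ belong to $\PP$, and there are unique $w^\pm\in H^s_+$ such that
\begin{equation}\label{eq:res}
 \lim_{t\to\pm\infty}\bigl\|u(t)-Q_p(t)-2\Rea\M_tw^\pm\bigr\|_{H^s}=0 .
\end{equation}
Moreover,
\begin{equation}\label{eq:ordered}
 \lim_{N\to\infty}\limsup_{t\to\pm\infty}
 \Bigl\|u(t)-\sum_{j\le N}R_{p_j}(\cdot-2a_jt)-2\Rea\M_tw^\pm\Bigr\|_{H^s}=0 .
\end{equation}
In both limits, $\M_tw^\pm$ may be replaced by $e^{iU(x)}e^{itD^2}w^\pm$.
\end{theorem}

\begin{re}
Theorem~\ref{thm:res} removes the hypothesis $u_0\in L^1$ from \cite[Theorem~1.3]{PT2}. The case $s\ge0$ is \cite[Theorem~B and Remark~14.4]{FR}, and the form of the statement is due to Frank and Read. The range $-\frac12<s<0$ is new. Our proof treats all $s$ at once and uses no Jost functions. If $\sum\sqrt{a_j}<\infty$, then \eqref{eq:ordered} allows one to replace $Q_p$ by the complete soliton series. This summability holds for $u_0\in L^1$ \cite[Lemma~5.8]{PT2}. In general the series need not belong to $L^2$ \cite{FR}.
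\end{re}

The second theorem decides when the conjecture holds with a free wave.

\begin{theorem}[The criterion for free radiation]\label{thm:free}
Let $s>-\frac12$ and $u_0\in H^s(\R;\R)$, and fix a sign. There is $u_\infty^\pm\in H^s(\R;\R)$ with
\begin{equation}\label{eq:free}
 \lim_{t\to\pm\infty}\bigl\|u(t)-Q_p(t)-e^{t\partial_x|D|}u_\infty^\pm\bigr\|_{H^s}=0
\end{equation}
if and only if either $u=Q_p$, or the limit
\begin{equation}\label{eq:cesaro}
 \gamma_\pm=\lim_{R\to\infty}\frac1R\int_0^Re^{iU(\mp x)}\,dx
\end{equation}
exists and has modulus one. In the second case $\Pi u_\infty^\pm=\gamma_\pm w^\pm$. The data satisfying \eqref{eq:free} form a meagre subset of $H^s(\R;\R)$.
\end{theorem}

\begin{re}
The criterion holds whenever $U$ has a limit at $\mp\infty$. This covers the classes in \cite{GGM,PT1,PT2}, and also every $u_0\in\partial_xH^{s+1}$.
\end{re}

The third theorem is the converse of the first. As in \cite{FR}, we say that $p^n\to p$ in $\PP$ if $(a^n_j)\to(a_j)$ in $\ell^1$, finite sequences being completed by zeros, and $p_j^n\to p_j$ whenever $a_j>0$.

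\begin{theorem}[The scattering data are global coordinates]\label{thm:inv}
For every $s>-\frac12$ and either sign, the map
$$
 \mathscr S^\pm:H^s(\R;\R)\to\PP\times H^s_+,\qquad u_0\mapsto(p,w^\pm),
$$
is a bijection. A sequence converges in $H^s$ if and only if its image converges, and the limits correspond.
\end{theorem}

\begin{re}
The case $s=0$ is \cite[Theorem~10.1]{FR}. We use its existence part to see that $\mathscr S^\pm$ has dense range. Continuity, properness and injectivity are proved here.
\end{re}

\subsection{Plan of the proofs}
Put $L=L_{u_0}$ and $\eps=(2t)^{-1}$. The explicit formula says that $\wh u(t,\eps\tau)$ is the value at frequency zero of $e^{i\tau(L-\eps X^*)}\Pi u_0$. Under this semigroup a wave packet moves to the left with speed one, while its frequency decreases at the rate $\eps$. A packet of initial frequency $\xi$ thus leaves the Hardy space at $x=-2t\xi$, which explains \eqref{eq:M}.

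While the frequency is bounded below, the gauge $e^{iU}$ reduces the evolution to the free one up to a trace class error. This gauge is a form of Tao's \cite{Tao}, and it enters the stationary theory in \cite{PT1,FR}. Our bound for its error degenerates at frequency zero, which every packet must reach. There we use a product of unitaries $e^{iT_{\phi_j}}$, one for each dyadic piece $\phi_j$ of $U$. The errors are commutators of Toeplitz operators, and their trace norms are summable. As in \cite{GGM}, conservation of norms turns weak limits into strong ones.

For the inverse problem, we compare the point evaluations of three potentials in one spectral representation. This yields a linear differential equation for the difference of two of their gauges.

Section~\ref{sec:lax} treats the Lax operator and Section~\ref{sec:wave} its wave operators. Theorems~\ref{thm:res} and~\ref{thm:free} are proved in Section~\ref{sec:res}, and Theorem~\ref{thm:inv} in Section~\ref{sec:inv}.

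\section{The Lax operator and its spectral measure}\label{sec:lax}
Fix $\rho\in(-\frac12,0)$ with $\rho\le s$. All potentials are real. Put $\|f\|_{H^r_\kappa}=\|(|D|+\kappa)^rf\|_2$, with $H^r=H^r_1$, and
$$
 \mathcal D=\Dom X^*\cap H^2_+,\qquad
 \mathcal S_+=\{g:\wh g\in C_c^\infty(0,\infty)\}.
$$
The semigroup $S_\sigma^*=e^{-i\sigma X^*}$ acts by $\wh{S_\sigma^*f}(\xi)=\wh f(\xi+\sigma)$, $\xi>0$. For $f,g\in\Dom X^*$ and $v\in H^\infty$, integration by parts in $\xi$ gives
\begin{gather}
 X^*f=xf+\tfrac1{2\pi i}I_+f,\qquad
 \langle X^*f,g\rangle-\langle f,X^*g\rangle=-\tfrac i{2\pi}I_+f\,\overline{I_+g},\label{eq:bdry}\\
 [X^*,T_v]f=\tfrac i{2\pi}(I_+f)\Pi v,\qquad I_+T_vf=\langle f,\Pi v\rangle.\label{eq:XT}
\end{gather}
We use the following known results.

\begin{prop}\label{prop:known}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $v\in H^\rho$ and $\kappa\ge1$, the norms of $T_v:H^{1/2}_\kappa\to H^{-1/2}_\kappa$ and $T_v:H^{1+\rho}_\kappa\to H^\rho_\kappa$ are at most $C\kappa^{-1/2-\rho}\|v\|_{H^\rho_\kappa}$. The operator $L_v$ is self-adjoint with form domain $H^{1/2}_+$, and its resolvent differs from that of $D$ by a compact operator.
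\item All eigenvalues of $L_v$ are negative and simple. If $L_v\varphi=-a\varphi$ and $\|\varphi\|_2=1$, then $|\langle\Pi v,\varphi\rangle|^2=2\pi a$.
\item For each $t$, the flow map $v\mapsto v(t)$ of \eqref{eq:BO} is continuous on every $H^r$, $r>-\frac12$.
\item For $v\in H^\infty$ there is a unitary $\Omega=\Omega_{v,t}$ on $L^2_+$ with $\Omega\Pi v=\Pi v(t)$ and $\Omega L_v=L_{v(t)}\Omega$. It maps $\mathcal D$ into $\Dom X^*$, and
\begin{equation}\label{eq:explicit}
 X^*\Omega f=\Omega(X^*-2tL_v)f,\qquad I_+\Omega f=I_+f\qquad(f\in\mathcal D).
\end{equation}
\end{enumerate}
\end{prop}
Parts (i) and (iii) are from \cite{KLV}; see also \cite[Lemma~2.2 and Theorem~2.3]{BKV1}. Part (ii) is \cite[Theorem~1.4]{BKV1}, which extends \cite{Wu}. Part (iv) is the operator form of the explicit formula \cite{Gerard}; see \cite[Lemma~5.3 and its proof]{PT2}.

By (i), interpolation and duality, there is $c>0$ such that
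\begin{equation}\label{eq:scale}
\begin{gathered}
 L_v\ge-\tfrac\kappa2\quad\text{and}\quad\|(L_v+\kappa)^rf\|_2\asymp\|f\|_{H^r_\kappa}\quad(|r|\le1+\rho)\\
 \text{whenever }\kappa\ge1\text{ and }\kappa^{-1/2-\rho}\|v\|_{H^\rho_\kappa}\le c.
\end{gathered}
\end{equation}
This extends the functional calculus to $H^r_+$ for $|r|\le1+\rho$. We write $q=\Pi v$ and $\Rs(z)=(L_v-z)^{-1}$. The resolvent is norm continuous in $v\in H^\rho$ as a map $H^{-1/2}_+\to H^{1/2}_+$. Let $\sigma_{f,g}$ be the spectral measure of $L_v$ for the pair $f,g$, and put $\nu_v=\sigma_{q,q}$. Since $\langle\Rs(z)q,q\rangle$ is continuous in $v$, so is $\nu_v$ in the vague topology. Parts (iii) and (iv) then give
\begin{equation}\label{eq:conserved}
 \nu_{v(t)}=\nu_v\qquad(v\in H^\rho,\ t\in\R).
\end{equation}
We fix the phases of the eigenfunctions by $\langle q,\varphi_j\rangle=\sqrt{2\pi a_j}$. Then $2\pi\sum a_j=\nu_v((-\infty,0))<\infty$.

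Call a subset of $H^s$ equicontinuous if $\|\one_{|D|>M}v\|_{H^s}\to0$ uniformly on it as $M\to\infty$. The next lemma is a variant of estimates in \cite{KLV} and \cite[Lemma~5.1]{PT2}.

\begin{lemma}\label{lem:equi}
A set $\mathcal V\subset H^\rho$ is bounded and equicontinuous in $H^s$ if and only if the measures $\langle\lambda\rangle^{2s}d\nu_v$, $v\in\mathcal V$, have bounded mass and are tight.
\end{lemma}
\begin{proof}
Let $\kappa$ be the least number allowed in \eqref{eq:scale}. Then $\|v\|_{H^\rho}\le c\kappa^{1/2}$. If $\kappa>1$, then
$$
 c^2\kappa^{1+2\rho}=\|v\|_{H^\rho_\kappa}^2\lesssim\int(\lambda+\kappa)^{2\rho}d\nu_v\lesssim\int\langle\lambda\rangle^{2\rho}d\nu_v .
$$
Under either hypothesis, $\mathcal V$ is therefore bounded in $H^\rho$, and we may fix a common $\kappa$.

Suppose that $\mathcal V$ is bounded in $H^{r_0}$, $r_0\ge\rho$, and fix $0<\delta<\frac12+\rho$. For $1+\rho\le r\le r_0+1$, Sobolev multiplication gives $\|vf\|_{H^{r-1}}\lesssim\|f\|_{H^{r-\delta}}$. Since $D+\kappa=(L_v+\kappa)+T_v$, the norm equivalence in \eqref{eq:scale} at $r-1$ and $r-\delta$ implies the one at $r$. It thus holds uniformly for $\rho\le r\le r_0+1$. Taking $f=q$ and iterating in $r_0$, we find that boundedness in $H^s$ is equivalent to boundedness of the masses.

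In that case the norms are equivalent at both $s$ and $s+1$. Equicontinuity means that, for each $\eta>0$, every $q$ is the sum of a vector of $H^s$ norm at most $\eta$ and a vector of $H^{s+1}$ norm at most $C_\eta$. Tightness is the same statement for the scale of $L_v$.
\end{proof}

For $f\in\Dom X^*$, put
$$
 \mu_f(z)=I_+f+\langle\Rs(z)f,q\rangle,\qquad
 N(f)=\|f\|_2+\inf_{y\in\R}\|(X^*-y)f\|_2 .
$$
By \eqref{eq:bdry}, $|I_+f|\lesssim N(f)$. The following commutator argument comes from \cite{GG,BKV2,PT1}.

\begin{lemma}\label{lem:comm}
Let $v\in H^\rho$, $z\notin\sigma(L_v)$ and $f,g\in\Dom X^*$. Then $\Rs(z)f\in\Dom X^*$, and, with $\Rs=\Rs(z)$,
\begin{gather}
 X^*\Rs f=\Rs X^*f-i\Rs^2f-\frac{i\mu_f(z)}{2\pi z}\Rs q,\qquad I_+\Rs f=-\frac{\mu_f(z)}z,\label{eq:comm}\\
 \langle\Rs X^*f,g\rangle-\langle\Rs f,X^*g\rangle-i\langle\Rs^2f,g\rangle
 -\frac i{2\pi z}\mu_f(z)\overline{\mu_g(\bar z)}=0.\label{eq:W}
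\end{gather}
Each $\varphi_j$ belongs to $\Dom X^*$, the triple $(a_j,\varphi_j,X^*\varphi_j)$ is continuous in $v\in H^\rho$, and
\begin{equation}\label{eq:eig}
 I_+\varphi_j=\sqrt{2\pi/a_j},\qquad (L_v+a_j)X^*\varphi_j=-i\varphi_j+\tfrac i{2\pi}(I_+\varphi_j)q .
\end{equation}
\end{lemma}
\begin{proof}
If $v\in H^\infty$ and $-z$ is large, the Neumann series for $\Rs(z)$ converges in the operator norm of $\Dom X^*$. Apply $X^*$ and $I_+$ to $(L_v-z)\Rs f=f$ and use \eqref{eq:XT} to get \eqref{eq:comm}. The graph of $X^*$ is closed and $I_+$ is continuous on it. Hence \eqref{eq:comm} extends to the resolvent set by analyticity, and then to $v\in H^\rho$ by approximation. Pairing with $g$ and using \eqref{eq:bdry} gives \eqref{eq:W}. Integration of \eqref{eq:comm} around $-a_j$ gives the assertions on the domain and on continuity. Taking $f=\varphi_j$ gives \eqref{eq:eig}.
\end{proof}

Absolute continuity of the positive spectrum is due to Pan and Tian \cite[Theorem~1.7]{PT1}. We need a translation invariant bound on the densities, and \eqref{eq:W} gives a short proof of both facts.

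\begin{lemma}\label{lem:density}
For $v\in H^\rho$, $f\in\Dom X^*$ and compact $\Delta\subset(0,\infty)$,
$$
 d\sigma_{f,f}\le C_\Delta N(f)^2\,d\lambda\quad\text{on }\Delta .
$$
The constant is uniform over a bounded set of $v\in H^\rho$ if the measures $\nu_v$ give uniformly small mass to short intervals meeting $\Delta$. In particular, $\Hc=\{\varphi_j\}^\perp$ is the absolutely continuous subspace of $L_v$.
\end{lemma}
\begin{proof}
Fix $\lambda_0>0$. It is not an eigenvalue, so it lies in an open interval $I\subset(\frac34\lambda_0,\frac32\lambda_0)$ with $\nu_v(I)\le\lambda_0/16$. Take $\psi\in C_c^\infty(I)$ equal to one near $\lambda_0$. By \eqref{eq:comm}, we have $\|(X^*-y)\Rs(z)f\|_2\lesssim|\Ima z|^{-2}(\|f\|_2+\|(X^*-y)f\|_2)$ for $z$ near $I$. The Helffer--Sj\"ostrand formula \cite[Section~2.2]{Davies} gives $N(\psi(L_v)f)\lesssim N(f)$. We may thus assume that $f$ has spectral support in $I$.

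Let $P_\eta$ be the Poisson kernel, and let $M$ be the finite supremum over $\lambda$ of
$$
 Y(\lambda)=\Ima\langle\Rs(\lambda+i\eta)f,f\rangle=\pi(P_\eta*\sigma_{f,f})(\lambda).
$$
Outside $I'=(\lambda_0/2,2\lambda_0)$ we have $Y\lesssim\|f\|_2^2$. Formula \eqref{eq:W} with $g=f$ computes $Y'=\Ima\langle\Rs^2f,f\rangle$. Its first two terms contribute $2\pi P_\eta*\Ima\sigma_{(X^*-y)f,f}$, for any real $y$. Integrating over $I'$, we obtain
$$
 M\le CN(f)^2+\frac1{\pi\lambda_0}\max_\pm\|\mu_f(\cdot\pm i\eta)\|^2_{L^2(I')}.
$$
The functions $\mu_f(\cdot\pm i\eta)-I_+f$ are $2\pi i\,\Pi(P_\eta*\sigma_{f,q})$ and $-2\pi i\,\Pi_-(P_\eta*\sigma_{f,q})$. By Cauchy--Schwarz,
$$
 |P_\eta*\sigma_{f,q}|^2\le(P_\eta*\sigma_{f,f})\,(P_\eta*\one_I\nu_v),
$$
so their squared $L^2$ norms are at most $4\pi M\nu_v(I)$. Hence $M\le CN(f)^2+8M\nu_v(I)/\lambda_0$, and $M\lesssim N(f)^2$ uniformly in $\eta$. Let $\eta\to0$ and cover $\Delta$ by finitely many neighborhoods. The last assertion follows because $\Dom X^*$ is dense and zero is not an eigenvalue.
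\end{proof}

\section{Hankel operators and modified wave operators}\label{sec:wave}
Let $\TT$ be the space of trace class operators from $H^{1/2}_+$ to $H^{-1/2}_+$. It contains the trace class $\mathfrak S_1$ of $L^2_+$ and is invariant under adjoints. Every $B\in\TT$ has an expansion
\begin{equation}\label{eq:expansion}
 B=\sum_k\langle\cdot,e_k\rangle b_k,\qquad\sum_k\|e_k\|_{H^{-1/2}}\|b_k\|_{H^{-1/2}}=\|B\|_\TT,
\end{equation}
and finite sums with $e_k,b_k\in\mathcal S_+$ are dense. Write $H_\phi f=\Pi_-(\phi f)$ for $f\in L^2_+$.

\begin{lemma}\label{lem:hankel}
We have
$$
 \|H_v^*H_\phi\|_{\mathfrak S_1}\lesssim\|v\|_{\dot H^{1/2}}\|\phi\|_{\dot H^{1/2}},\qquad
 \|H_v^*H_\phi\|_{\TT}\lesssim\|v\|_{H^\rho}\|\phi\|_{H^{1+\rho}}.
$$
\end{lemma}
\begin{proof}
The squared Hilbert--Schmidt norm of $(1+|D|)^{r}H_\phi(1+D)^{-r'}$ is
$$
 \frac1{4\pi^2}\int_0^\infty|\wh\phi(-k)|^2\int_0^k\frac{(1+k-\xi)^{2r}}{(1+\xi)^{2r'}}\,d\xi\,dk .
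$$
For $r=r'=0$ the inner integral is $k$. For $r'=\frac12$ and $r=\pm\frac12$ it is at most $2(1+k)^{\pm1}\log(1+k)$. Use the lower sign for $v$ and the upper sign for $\phi$, and recall that $\rho>-\frac12$.
\end{proof}

Let $u_0\in H^\rho$ and $L=L_{u_0}$. The following wave operators carry a scalar modifier of Dollard's type \cite{Dollard}.

\begin{prop}\label{prop:wave}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item The strong limits
\begin{equation}\label{eq:wave}
 \W_\pm=\lim_{\tau\to\pm\infty}e^{iU(-\tau)}e^{-i\tau L}e^{i\tau D}
 =\lim_{\tau\to\pm\infty}e^{-i\tau L}T_{e^{iU}}e^{i\tau D}
\end{equation}
exist. They are isometries of $L^2_+$ onto $\Hc$, and $L\W_\pm=\W_\pm D$.
\item They are strongly continuous in $u_0\in H^\rho$.
\item Fix $x\in\R$ and put $\wh g_\kappa(\xi)=\sqrt\kappa\,e^{-ix\xi}/(\xi+\kappa)$ for $\xi>0$. Then $\|\W_\pm g_\kappa-e^{iU(x)}g_\kappa\|_2\to0$ as $\kappa\to\infty$.
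\end{enumerate}
\end{prop}
\begin{proof}
The function $U$ is the sum of an $H^{1+\rho}$ function and a primitive of $\one_{|D|\le1}u_0$. Hence $A=e^{iU}$ is a multiplier on $H^r$ for $|r|\le1+\rho$, strongly continuous in $u_0$. Also $U(x-\tau)-U(-\tau)\to0$ as $|\tau|\to\infty$, for each $x$. Since $e^{i\tau D}g=g(\cdot+\tau)$, the two expressions in \eqref{eq:wave} differ by a term tending strongly to zero.

Fix $\delta>0$. As $DA=u_0A\in H^\rho$, the function $A_\delta=\one_{|D|>\delta/2}D^{-1}(u_0A)$ belongs to $H^{1+\rho}$, and $A-A_\delta$ has spectrum in $[-\delta/2,\delta/2]$. If $\wh g$ has compact support in $[\delta,\infty)$, then
\begin{equation}\label{eq:C}
 LT_Ag-T_ADg=\Pi\bigl(u_0\Pi_-(Ag)\bigr)=\mathcal Cg,\qquad\mathcal C=H_{u_0}^*H_{A_\delta}.
\end{equation}
By Lemma~\ref{lem:hankel}, $\mathcal C$ belongs to $\TT$ and is continuous in $u_0$.

For real $\psi\in C_c^\infty(\delta,\infty)$ and large $\kappa$, put $\mathcal J=(L+\kappa)^{-1}T_A(D+\kappa)\psi(D)$. By \eqref{eq:C}, both $L\mathcal J-\mathcal JD$ and $\mathcal J-T_A\psi(D)$ are trace class. Pearson's theorem \cite{Pearson}, \cite[Theorem~XI.7]{RS} states that a trace class intertwining error implies the existence of the wave operators on the absolutely continuous subspace. Apply it to $\mathcal J$ and $\mathcal J^*$. Compact errors do not affect these limits. We conclude that \eqref{eq:wave} exists, and that $e^{-i\tau D}\psi(D)T_A^*e^{i\tau L}f$ converges for $f\in\Hc$. The first expression in \eqref{eq:wave} shows that $\W_\pm$ is an isometry. The second gives the intertwining, so $\Ran\W_\pm\subset\Hc$.

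The Fourier kernel of $[A,\psi(D)]$ is a multiple of $\wh{u_0A}(\xi-\eta)\frac{\psi(\xi)-\psi(\eta)}{\xi-\eta}$, which is square integrable. Since $\psi(L)-\psi(D)$ is compact, so is $\psi(L)-T_A\psi(D)T_A^*$. For $f\in\Hc$ it follows that
$$
 \psi(L)f=\lim_{\tau\to\pm\infty}e^{-i\tau L}T_A\psi(D)T_A^*e^{i\tau L}f\in\Ran\W_\pm .
$$
As $\delta$ and $\psi$ vary, these vectors are dense in $\Hc$. This proves (i). By \eqref{eq:scale}, $\W_\pm$ and $\W_\pm^*$ are bounded on $H^r_+$ for $|r|\le1+\rho$, uniformly for bounded $u_0$.

We prove (ii) and (iii) for $\W=\W_+$; the other sign is identical. Put $\W(T)=e^{-iTL}T_Ae^{iTD}$, take $g$ as in \eqref{eq:C}, and expand $\mathcal C$ as in \eqref{eq:expansion}. Since $\|\W(T)g\|_2\le\|\W g\|_2$, Plancherel's theorem in $\tau$ gives
\begin{equation}\label{eq:pearson}
\begin{aligned}
 \|(\W-\W(T))g\|_2^2&\le2|\langle(\W-\W(T))g,\W g\rangle|
 \le2\int_T^\infty|\langle\mathcal Ce^{i\tau D}g,\W e^{i\tau D}g\rangle|\,d\tau\\
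 &\lesssim\sum_k\|\langle e^{i\tau D}g,e_k\rangle\|_{L^2(T,\infty)}\,\|\wh g\,\wh{\W^*b_k}\|_2 .
\end{aligned}
\end{equation}
Because $\mathcal C$ is continuous in $\TT$, the convergence $\W(T)g\to\W g$ is uniform along any convergent sequence of potentials, for $g\in\mathcal S_+$. Each $\W(T)$ is strongly continuous in $u_0$, so (ii) follows.

For (iii), the part of $g_\kappa$ with frequencies below one tends to zero in $L^2$. Apply \eqref{eq:pearson}, with $T=0$ and $\delta=1$, to frequency truncations of the other part. The right side is at most $C\sum_k\|\wh g_\kappa\wh e_k\|_2\|\wh g_\kappa\wh{\W^*b_k}\|_2$. This tends to zero, since $(1+\xi)^{1/2}|\wh g_\kappa|$ is at most one and tends to zero pointwise. Thus $\W g_\kappa-T_Ag_\kappa\to0$. Finally, $g_\kappa$ concentrates at $x$ and $A$ is continuous.
\end{proof}

We define the radiation profiles by $w^\pm=\W_\pm^*\Pi u_0\in H^\rho_+$. Then
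\begin{equation}\label{eq:decomp}
 \Pi u_0=\sum_j\sqrt{2\pi a_j}\,\varphi_j+\W_\pm w^\pm,\qquad
 d\nu_{u_0}=\sum_j2\pi a_j\delta_{-a_j}+|\wh{w^\pm}(\lambda)|^2\frac{d\lambda}{2\pi}.
\end{equation}
By Lemma~\ref{lem:equi}, $u_0\in H^s$ if and only if $w^\pm\in H^s_+$.

Equation \eqref{eq:BO} is invariant under $u(t,x)\mapsto u(-t,-x)$. On $L^2_+$ this symmetry is implemented by $f\mapsto\overline{f(-\,\cdot)}$. It replaces $p_j$ by $-\bar p_j$, and exchanges $\W_+$ with $\W_-$ and $\M_t$ with $\M_{-t}$. From now on we therefore treat the plus sign, and write $\W=\W_+$ and $w=w^+$.

\section{Soliton resolution for arbitrary initial data}\label{sec:res}
\subsection{A dyadic gauge transformation}
Trace class bounds for commutators of Toeplitz operators are classical \cite{HH}. They enter through the first part of the next lemma.

\begin{lemma}\label{lem:gauge}
Let $v,\phi,\phi_0,\dots,\phi_J\in H^\infty$ be real.
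\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $e^{-iT_\phi}L_{v+\phi'}e^{iT_\phi}=L_v+B(v,\phi)$, where
$$
 B(v,\phi)=i\int_0^1e^{-i\theta T_\phi}\bigl(H_{v+\theta\phi'}^*H_\phi-H_\phi^*H_{v+\theta\phi'}\bigr)e^{i\theta T_\phi}\,d\theta .
$$
The map $B$ extends continuously from $H^\rho\times H^{1+\rho}$ to $\TT$.
\item Put $W=e^{iT_{\phi_0}}\cdots e^{iT_{\phi_J}}$, and let $m\ge\sum\|\phi_j\|_2$. Then $W$ is bounded on $\mathcal D$, and there are $\zeta\in L^2_+$ and $K\in\mathfrak S_1$ with $\|\zeta\|_2\le m$, $\|K\|_{\mathfrak S_1}\le m^2$ and
\begin{equation}\label{eq:WX}
 I_+Wf=I_+f+i\langle f,\zeta\rangle,\qquad
 W^*X^*Wf=X^*f-\tfrac1{2\pi}(I_+f)\zeta+Kf .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Since $i[D,T_\phi]=T_{\phi'}$, the derivative of $e^{-i\theta T_\phi}L_{v+\theta\phi'}e^{i\theta T_\phi}$ is the conjugate of $i[T_\phi,T_{v+\theta\phi'}]$ by the same unitary. Also $[T_\phi,T_v]=H_v^*H_\phi-H_\phi^*H_v$. This gives the formula. Continuity follows from Lemma~\ref{lem:hankel}, because $H^{1+\rho}$ multiplies $H^{\pm1/2}$.

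For (ii), each $T_{\phi_j}$ is bounded on $\mathcal D$ by \eqref{eq:XT}. Solve $W'(\theta)=iT_{\phi(\theta)}W(\theta)$, $W(0)=I$, with $\phi(\theta)=\phi_{J-\lfloor\theta\rfloor}$. Then $W(J+1)=W$. Put $\zeta(\theta)=\int_0^\theta W(r)^*\Pi\phi(r)\,dr$. By \eqref{eq:XT}, $I_+W(\theta)f=I_+f+i\langle f,\zeta(\theta)\rangle$ and
$$
 \frac d{d\theta}W(\theta)^*X^*W(\theta)f=-\frac1{2\pi}\bigl(I_+f+i\langle f,\zeta(\theta)\rangle\bigr)\zeta'(\theta).
$$
Integrate, using $\int\|\zeta'\|_2\le m$.
\end{proof}

Put $v_{-1}=u_0$ and, for $j\ge0$,
$$
 v_j=\one_{|D|\le2^{-j}}u_0,\qquad\phi_j=\partial_x^{-1}(v_{j-1}-v_j),\qquad B_j=B(v_j,\phi_j).
$$
Then $\phi_0\in H^{1+\rho}$. For $j\ge1$ the numbers $d_j=\|\phi_j'\|_2$ are square summable, and
\begin{equation}\label{eq:dyadic}
 \|\phi_j\|_2\le2^jd_j,\qquad\|\phi_j\|_{\dot H^{1/2}}\le2^{j/2}d_j,\qquad\|\phi_j'\|_\infty\lesssim2^{-j/2}d_j .
\end{equation}
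Lemma~\ref{lem:hankel} and Cauchy--Schwarz give the key bound
\begin{equation}\label{eq:summable}
 \sum_{j\ge1}\|B_j\|_{\mathfrak S_1}\lesssim\sum_{j\ge1}d_j\Bigl(\sum_{k\ge j}2^{j-k}d_k^2\Bigr)^{1/2}\lesssim\sum_{j\ge1}d_j^2<\infty .
\end{equation}
For $t\ge1$ we stop at the index $J$ with $2^J\le\sqrt t<2^{J+1}$. Since $d_j\to0$,
\begin{equation}\label{eq:small}
 m:=\sum_{j=0}^J\|\phi_j\|_2=o(\sqrt t),\qquad\|v_J\|_2+\|v_J\|_\infty=o(1)\qquad(t\to\infty).
\end{equation}

\begin{lemma}\label{lem:twoforms}
For $g\in L^2_+$, $\|e^{iU}e^{itD^2}g-\M_tg\|_2\to0$ as $t\to\infty$.
\end{lemma}
\begin{proof}
We may assume that $g\in\mathcal S_+$. Put $V=U-\sum_{j\le J}\phi_j$, so that $V'=v_J$ and $\|U-V\|_2\le m$. Since $\|e^{itD^2}g\|_\infty\lesssim t^{-1/2}$, replacing $U$ by $V$ changes each term by $O(m/\sqrt t)$. Next,
$$
 e^{-itD^2}e^{iV}e^{itD^2}=e^{iV(x-2tD)}=e^{ix^2/4t}e^{iV(-2tD)}e^{-ix^2/4t}.
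$$
The two quadratic phases may be dropped, because $|e^{ix^2/4t}-1|\le|x|/\sqrt t$ and $\|xe^{iV(-2tD)}g\|_2\lesssim1+\sqrt t\,\|v_J\|_2=o(\sqrt t)$.
\end{proof}

\subsection{Asymptotics on the continuous and discrete subspaces}
Let $t_n\to\infty$ and $M_n\to\infty$ be arbitrary sequences. Put $u_n=\one_{|D|\le M_n}u_0$, $L_n=L_{u_n}$ and $\Omega_n=\Omega_{u_n,t_n}$. By \eqref{eq:conserved} and Lemma~\ref{lem:equi}, $u_n(t_n)$ is bounded in $H^\rho$. Hence, by \eqref{eq:scale}, the $\Omega_n$ are uniformly bounded on $H^r_+$ for $|r|\le\frac12$. For large $n$ the dyadic pieces of $u_n$ are those of $u_0$, except that $\phi_0$ becomes $\phi_{0,n}=\one_{|D|\le M_n}\phi_0$. In particular, the primitives $U_n$ converge uniformly to $U$.

\begin{prop}\label{prop:rad}
For every $g\in L^2_+$, $\|\Omega_n\W g-\M_{t_n}g\|_2\to0$.
\end{prop}
\begin{proof}
We may assume that $\wh g\in C_c^\infty(2\delta,\Lambda)$ with $\delta>0$. Write $t=t_n$ and $\eps=(2t)^{-1}$. Constants may depend on $g$ and $u_0$, but not on $n$. Choose $\chi\in C_c^\infty(\delta,\Lambda)$ equal to one on the support of $\wh g$, and put
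$$
 h=\chi(D)\bigl(e^{iU}e^{itD^2}g\bigr),\qquad\Psi(\tau)=\Omega_n^*S_{\eps\tau}^*h .
$$
Then $h\in\mathcal S_+$ and $\|h\|_\infty\lesssim\sqrt\eps$, and $\|h-\M_tg\|_2\to0$ by Lemma~\ref{lem:twoforms}. As $\Omega_n\W$ and $\M_t$ are isometries, it suffices to prove that
\begin{equation}\label{eq:goal}
 \langle\Omega_n\W g,h\rangle-\langle\M_tg,h\rangle\to0 .
\end{equation}

\emph{Step 1. A pairing identity and smoothing estimates.}
Let $F$ be a $C^1$ function of $\tau$ with values in $\mathcal D$, and let $r=F'-i(L_n-\eps X^*)F$ be its residual. By \eqref{eq:explicit}, $(\Omega_nF)'=-i\eps X^*\Omega_nF+\Omega_nr$. Hence \eqref{eq:bdry} gives
\begin{equation}\label{eq:pairing}
 \frac d{d\tau}\langle F,\Psi\rangle=\langle r,\Psi\rangle-\frac\eps{2\pi}I_+F(\tau)\,\overline{\wh h(\eps\tau)} .
\end{equation}
Put $\tau_1=\delta/\eps$ and $\tau_2=\Lambda/\eps$. The last term vanishes for $\tau\le\tau_1$, and $\Psi(\tau_2)=0$.

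For $b\in H^{-1/2}_+$, let $\tilde b=\one_{D\le\Lambda}\Omega_nb$. Then $\langle b,\Psi(\tau)\rangle=\int\tilde b\,\bar h\,e^{i\eps\tau x}dx$. By Plancherel's theorem,
\begin{equation}\label{eq:smooth1}
 \|\langle b,\Psi\rangle\|_{L^2(0,\infty)}\lesssim\eps^{-1/2}\|h\|_\infty\|\tilde b\|_2\lesssim\|b\|_{H^{-1/2}} .
\end{equation}

In the rest of this proof, $\phi_0$ and $B_0$ are formed with $\phi_{0,n}$. Put $v=v_J$, $V=U_n-\sum_{j\le J}\phi_j$ and
$$
 \Phi_0(\tau,x)=e^{-i\eps\tau x-i\eps\tau^2/2}g(x+\tau),\qquad\Phi=e^{iV}\Phi_0 .
$$
These Schwartz functions solve $\Phi_0'=i(D-\eps x)\Phi_0$ and $\Phi'=i(D-v-\eps x)\Phi$. Let $\Theta$ be either one. Then $|\Theta|=|g(\cdot+\tau)|$, and $|D\Theta|\lesssim(|g|+|g'|)(\cdot+\tau)$ for $0\le\tau\le\tau_2$. For a Hardy vector $e$ we have $\langle\Pi\Theta,e\rangle=\langle(1+D)\Theta,(1+D)^{-1}e\rangle$. Young's inequality gives
\begin{align}
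 \|\langle\Pi\Theta,e\rangle\|_{L^2(0,\tau_2)}&\lesssim\|e\|_{H^{-1/2}},\label{eq:smooth2}\\
 \|\langle\Pi\Theta,e\rangle\|_{L^2(T,\infty)}&\le\|g\|_1\|e\|_{L^2(|x|>T/2)}+\|g\|_{L^1(|x|>T/2)}\|e\|_2 .\label{eq:tail}
\end{align}
From \eqref{eq:expansion}, \eqref{eq:smooth1} and \eqref{eq:smooth2},
\begin{equation}\label{eq:trace}
 \int_0^{\tau_2}|\langle B\Pi\Theta,\Psi\rangle|\,d\tau\lesssim\|B\|_\TT\qquad(B\in\TT).
\end{equation}

\emph{Step 2. Bounded values of $\tau$.}
The generator $G_n$ of the contraction semigroup $\Omega_n^*S_{\eps\tau}^*\Omega_n$ equals $i(L_n-\eps X^*)$ on $\mathcal D$. For $f\in\mathcal D$, the vector $f_n=(1-iL_n)^{-1}f$ belongs to $\mathcal D$, and $X^*f_n$ is bounded by \eqref{eq:comm}. Thus $(1-G_n)f_n\to f$, and $(1-G_n)^{-1}\to(1-iL)^{-1}$ strongly. By the Trotter--Kato theorem \cite[Theorem~IX.2.16]{Kato}, the semigroups converge strongly to $e^{i\tau L}$. For fixed $T$ and $\eps T<\delta$, this yields
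\begin{equation}\label{eq:step2}
 \langle\Omega_n\W g,h\rangle=\langle S_{\eps T}^*\Omega_n\W g,S_{\eps T}^*h\rangle=\langle e^{iTL}\W g,\Psi(T)\rangle+o(1).
\end{equation}

\emph{Step 3. The interval $[T,\tau_1]$.}
Here $\Phi_0$ has frequencies in $[\delta,\Lambda]$. Put $F_1=\Pi(e^{iU_n}\Phi_0)$. Since $X^*\Pi=\Pi x$ on Schwartz functions, \eqref{eq:C} shows that its residual is $-i\mathcal C_n\Phi_0$, where $\mathcal C_n\to\mathcal C$ in $\TT$. Approximate $\mathcal C$ by finite rank operators. Then \eqref{eq:smooth1}, \eqref{eq:tail} and \eqref{eq:trace} give
$$
 \lim_{T\to\infty}\limsup_{n\to\infty}\int_T^{\tau_1}|\langle\mathcal C_n\Phi_0,\Psi\rangle|\,d\tau=0 .
$$
As $n\to\infty$, $F_1(T)$ tends to $T_{e^{iU}}e^{iTD}g$. By \eqref{eq:wave}, this differs from $e^{iTL}\W g$ by $o(1)$ as $T\to\infty$. Hence \eqref{eq:pairing} and \eqref{eq:step2} give
\begin{equation}\label{eq:step3}
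 \langle\Omega_n\W g,h\rangle=\langle F_1(\tau_1),\Psi(\tau_1)\rangle+o(1).
\end{equation}

\emph{Step 4. Change of gauge at $\tau_1$.}
Put $W=e^{iT_{\phi_0}}\cdots e^{iT_{\phi_J}}$ and $F_2=W\Pi\Phi$. For $f\in L^2_+$ and real $c$, the spectral theorem gives $\|(e^{iT_\phi}-e^{ic})f\|_2\le\|(\phi-c)f\|_2$. Since $\Phi_0(\tau_1)\in L^2_+$, both $F_1(\tau_1)$ and $F_2(\tau_1)$ differ from $e^{iU_n(-\tau_1)}\Phi_0(\tau_1)$ in $L^2$ by at most
$$
 \|v\|_\infty\|xg\|_2+\sum_{j\le J}\bigl\|\bigl(\phi_j(\cdot-\tau_1)-\phi_j(-\tau_1)\bigr)g\bigr\|_2 .
$$
Each term tends to zero, since $\phi_j$ vanishes at infinity, uniformly in $n$. For $j\ge1$ the terms are $O(2^{-j/2})$ by \eqref{eq:dyadic}. We may therefore replace $F_1$ by $F_2$ in \eqref{eq: step3}.

\emph{Step 5. The residual on $[\tau_1,\tau_2]$.}
Put $\Gamma_j=e^{iT_{\phi_{j+1}}}\cdots e^{iT_{\phi_J}}$. For $j\ge1$, the bound $\|[D,e^{\pm iT_{\phi_j}}]\|\le\|\phi_j'\|_\infty$ is summable. Thus $\Gamma_j$ and $\Gamma_j^*$ are uniformly bounded on $H^1_+$, and hence on $H^{\pm1/2}_+$. Since $\phi_{0,n}$ is bounded in $H^{1+\rho}$, $W$ is also uniformly bounded on $H^{\pm1/2}_+$. Lemma~\ref{lem:gauge} gives $W^*L_nW=L_v+\sum_{j\le J}\Gamma_j^*B_j\Gamma_j$. With \eqref{eq:WX}, the residual of $F_2$ is
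\begin{equation}\label{eq:residual}
 -iW\Bigl[\Pi(v\Pi_-\Phi)+\frac\eps{2\pi}\wh\Phi(\tau,0)\zeta-\eps K\Pi\Phi+\sum_{j\le J}\Gamma_j^*B_j\Gamma_j\Pi\Phi\Bigr].
\end{equation}
We show that each term contributes $o(1)$ to $\int_{\tau_1}^{\tau_2}|\langle r,\Psi\rangle|\,d\tau$. The substitution $x=y-\tau$ gives
\begin{equation}\label{eq:Phihat}
 \Bigl|\wh\Phi(\tau,\xi)-e^{i\xi\tau+i\eps\tau^2/2+iV(-\tau)}\wh g(\xi+\eps\tau)\Bigr|
 \le\int|V(y-\tau)-V(-\tau)||g(y)|\,dy .
\end{equation}
The right side has $L^2_\tau$ norm at most $\|v\|_2\|yg\|_1$. So $\sup_\xi\|\wh\Phi(\cdot,\xi)\|_{L^2_\tau}\lesssim\eps^{-1/2}$.

Because $v$ has frequencies in $[-2^{-J},2^{-J}]$,
$$
 \Pi(v\Pi_-\Phi)=\frac1{2\pi}\int_{-2^{-J}}^0\wh\Phi(\tau,\xi)\,\Pi(ve^{i\xi x})\,d\xi .
$$
By \eqref{eq:smooth1}, the first term of \eqref{eq:residual} contributes $O(2^{-J}\eps^{-1/2}\|v\|_2)$ and the second $O(\eps^{1/2}m)$. By \eqref{eq:trace}, the third contributes $O(\eps m^2)$. All three tend to zero by \eqref{eq:small}.

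The $j$th term of the sum contributes $O(\|B_j\|_\TT)$. In view of \eqref{eq:summable} and the convergence of $B_0$ in $\TT$, it suffices to treat a fixed $j$, with $B_j$ replaced by $\langle\cdot,e\rangle b$ for fixed $e,b\in\mathcal S_+$. Lemma~\ref{lem:gauge}(ii), applied to $\Gamma_j^*$, gives $\|X^*\Gamma_j^*e\|_2\lesssim1+m^2$ and $|I_+\Gamma_j^*e|\lesssim m$. By \eqref{eq:bdry},
$$
 \|\Gamma_j^*e\|_{L^2(|x|>\tau_1/2)}\lesssim\eps(1+m^2)+\eps^{1/2}m\to0 .
$$
Now \eqref{eq:tail} with $T=\tau_1$, together with \eqref{eq:smooth1}, shows that this contribution tends to zero.

\emph{Step 6. The boundary term.}
By \eqref{eq:WX}, $I_+F_2=\wh\Phi(\tau,0)+i\langle\Pi\Phi,\zeta\rangle$. Use \eqref{eq:Phihat}, \eqref{eq:smooth2} and $\|U_n-V\|_2\le m$ to get
$$
 \bigl\|I_+F_2-e^{i\eps\tau^2/2+iU_n(-\tau)}\wh g(\eps\tau)\bigr\|_{L^2(0,\tau_2)}\lesssim1+m=o(\eps^{-1/2}).
$$
Integrate \eqref{eq:pairing} over $[\tau_1,\tau_2]$ and substitute $\tau=2t\xi$. Since $U_n\to U$ uniformly,
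$$
 \langle F_2(\tau_1),\Psi(\tau_1)\rangle=\frac1{2\pi}\int_\delta^\Lambda e^{it\xi^2+iU(-2t\xi)}\wh g(\xi)\overline{\wh h(\xi)}\,d\xi+o(1).
$$
Together with Steps 3 and 4, this proves \eqref{eq:goal}.
\end{proof}

The argument for the eigenfunctions goes back to \cite{GGM}; see also \cite{BKV2,PT2}. Let $(-a_{j,n},\varphi_{j,n})$ be the eigenpairs of $L_n$.

\begin{lemma}\label{lem:sol}
If $t_n(a_{j,n}-a_j)\to0$, then
$$
 \bigl\|\sqrt{2\pi a_j}\,\Omega_n\varphi_j-\Pi R_{p_j}(\cdot-2a_jt_n)\bigr\|_2\to0 .
$$
\end{lemma}
\begin{proof}
Put $\Xi_nf=(\Omega_nf)(\cdot+2a_{j,n}t_n)$. By \eqref{eq:explicit}, for $f\in\mathcal D$,
\begin{equation}\label{eq:frame}
 X^*\Xi_nf=\Xi_n\bigl(X^*-2t_n(L_n+a_{j,n})\bigr)f,\qquad I_+\Xi_nf=I_+f .
\end{equation}
Apply this to the vectors $f_n=(1-iL_n)^{-1}f$ of Step 2, divide by $2t_n$, and test against $\mathcal S_+$. We find that $\Xi_ne\rightharpoonup0$ for $e=(L+a_j)(1-iL)^{-1}f$. By density, the same holds for every $e\perp\varphi_j$, and in particular for $e=(X^*+p_j)\varphi_j$.

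Now apply \eqref{eq:frame} to $\varphi_{j,n}$ and use Lemma~\ref{lem:comm}. The sequence $\Xi_n\varphi_{j,n}$ is bounded in $\Dom X^*$. Each weak limit $G$ satisfies $(X^*+p_j)G=0$ and $I_+G=\sqrt{2\pi/a_j}$. Thus $\wh G(\xi)=\sqrt{2\pi/a_j}\,e^{ip_j\xi}$, that is, $\sqrt{2\pi a_j}\,G=\Pi R_{p_j}$. Since $\|G\|_2=1$, the convergence is strong.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:res}: resolution without decay}
\begin{proof}
We have seen that $p\in\PP$ and $w\in H^s_+$. Let $t_n\to\infty$. By Proposition~\ref{prop:known}(iii) and Lemma~\ref{lem:comm}, we can choose $M_n\ge n$ so large that $\|u_n(t_n)-u(t_n)\|_{H^\rho}\le1/n$, and $t_n|a_{j,n}-a_j|\le1/n$ for the eigenvalues of $L$ with $j\le n$. The $\Omega_n$ are uniformly bounded on $H^\rho_+$, so
$$
 \Pi u(t_n)=\Omega_n\Pi u_n+o(1)=\Omega_n\Pi u_0+o(1)\quad\text{in }H^\rho .
$$
Insert \eqref{eq:decomp}. By density, Proposition~\ref{prop:rad} gives $\Omega_n\W w-\M_{t_n}w\to0$ in $H^\rho$. Lemma~\ref{lem:sol} handles the first $N$ eigenfunctions. The rest of the sum has squared $L^2$ norm $2\pi\sum_{j>N}a_j$. As $(t_n)$ is arbitrary, \eqref{eq:ordered} holds in $H^\rho$.

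The same applies to $Q_p$, whose radiation profile vanishes by \eqref{eq:decomp}. Subtraction gives \eqref{eq:res} in $H^\rho$. By \eqref{eq:conserved} and Lemma~\ref{lem:equi}, the three families in \eqref{eq:res} are bounded and equicontinuous in $H^s$. Hence \eqref{eq:res} holds in $H^s$. The profile is unique because $\M_t$ is an isometry.

By Lemma~\ref{lem:equi}, $Q_p(t)$ is bounded in $H^{s+1}$. The soliton speeds are distinct, so
$$
 \lim_{t\to\infty}\Bigl\|\sum_{j\le N}R_{p_j}(\cdot-2a_jt)\Bigr\|_{H^{s+1}}^2=\sum_{j\le N}\|R_{p_j}\|_{H^{s+1}}^2\lesssim\sum_ja_j .
$$
Interpolation between $H^\rho$ and $H^{s+1}$ gives \eqref{eq:ordered} in $H^s$ for $Q_p$, and then \eqref{eq:res} gives it for $u$.

Finally, $e^{iU}$ multiplies $H^s$ and $H^{s+1}$, since $\phi_0\in H^{s+1}$ and $v_0\in H^\infty$. Lemma~\ref{lem:twoforms}, interpolation and density show that $e^{iU}e^{itD^2}w-\M_tw\to0$ in $H^s$.
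\end{proof}

\subsection{Proof of Theorem~\ref{thm:free}: the criterion for free radiation}
\begin{proof}
By \eqref{eq:decomp}, $w=0$ exactly when $u=Q_p$. Assume that $w\ne0$, and put $b_R(\xi)=e^{iU(-R\xi)}$. By Theorem~\ref{thm:res}, \eqref{eq:free} is equivalent to the convergence of $b_R\wh w$ in $L^2(\langle\xi\rangle^{2s}d\xi)$ as $R\to\infty$. The average in \eqref{eq:cesaro} is $\int_0^1b_R$. It tends to a unimodular $\gamma$ if and only if $b_R\to\gamma$ in $L^2(0,1)$. By scaling, $b_R$ then converges in every $L^2(0,\Lambda)$. This proves sufficiency and the formula for $u_\infty^+$.

Conversely, \eqref{eq:free} implies that $b_R$ converges in $L^2(\Delta)$ for some compact $\Delta\subset(0,\infty)$ of positive measure. The limit $\gamma(\cdot)$ is unimodular. For each $\theta>0$, the identity $b_R(\theta\xi)=b_{\theta R}(\xi)$ gives $\gamma(\theta\xi)=\gamma(\xi)$ almost everywhere on $\Delta\cap\theta^{-1}\Delta$. By Fubini's theorem, $\gamma$ is constant. Given $c\in(0,1)$, choose a compact interval $I\subset(0,\infty)$ with $[c,1]\subset\xi I$ for all $\xi\in\Delta$. Then
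$$
 \int_c^1|b_R-\gamma|^2\lesssim\int_I\int_\Delta|b_{\theta R}(\xi)-\gamma|^2\,d\xi\,d\theta\to0 .
$$
Thus $b_R\to\gamma$ in $L^2(0,1)$.

For each $N$, the data with $|\int_0^1b_R|\ge\frac12$ for all $R\ge N$ form a closed subset of $H^s$. It contains none of the functions $f+\eta\,\partial_x\langle x\rangle^{1/4}$ with $f\in C_c^\infty$ and $\eta\ne0$, because for them integration by parts gives $\int_0^1b_R=O(R^{-1/4})$. These functions are dense, so the closed set has empty interior. The data with $w=0$ belong to $H^{s+1}$, which is meagre in $H^s$.
\end{proof}

\section{The inverse problem in the sharp well-posedness space}\label{sec:inv}
\subsection{The coordinate operator in the spectral representation}
Write $f^\sharp=\wh{\W^*f}$, so that $d\sigma_{f,g}=f^\sharp\overline{g^\sharp}\,d\lambda/2\pi$ on $(0,\infty)$. In this subsection, local spaces refer to $(0,\infty)$. For $f\in\Dom X^*$, Lemma~\ref{lem:density} bounds $f^\sharp$ in $L^\infty_{\rm loc}$ by $N(f)$. The boundary values $\mu_f^\pm(\lambda)=\mu_f(\lambda\pm i0)$ therefore exist in $L^2_{\rm loc}$, and
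\begin{equation}\label{eq:plemelj}
 \mu_f^+-\mu_f^-=if^\sharp\,\overline{\wh w}.
\end{equation}

We shall twice use the following observation, in which objects with index $n$ belong to the $n$th potential.
\begin{enumerate}[label=$(\ast)$]
\item Consider a bounded sequence of potentials in $H^\rho$ whose profiles $w_n$ converge in $H^\rho$. If $\|e_n\|_2\to0$ and $e_n^\sharp$ is bounded in $L^\infty_{\rm loc}$, then the boundary values of $\langle\Rs_n(z)e_n,q_n\rangle$ tend to zero in $L^2_{\rm loc}$.
\end{enumerate}
Indeed, on a compact neighborhood of a given compact set, the density $e_n^\sharp\overline{\wh w_n}$ tends to zero in $L^2$. The rest of the spectral measure contributes $O(\|e_n\|_2)$ uniformly on the given set.

The next lemma is a weak form, for rough potentials, of the Fokas--Ablowitz equation in the spectral parameter \cite{FA}. For $L^2$ potentials, compare \cite[(2.3)]{FR}.

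\begin{lemma}\label{lem:ode}
Let $u_0\in H^\rho$ and $f\in\Dom X^*$. Then $f^\sharp$ is locally absolutely continuous, and
\begin{equation}\label{eq:ode}
 i\partial_\lambda f^\sharp=\mathcal Nf:=(X^*f)^\sharp-\frac i{2\pi\lambda}\mu_f^-\,\wh w .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:plemelj}, the distributional jump across $(0,\infty)$ of the left side of \eqref{eq:W} is $i$ times
\begin{equation}\label{eq:jump}
 (\mathcal Nf)\,\overline{g^\sharp}-f^\sharp\,\overline{\mathcal Ng}-i\partial_\lambda\bigl(f^\sharp\overline{g^\sharp}\bigr).
\end{equation}
So \eqref{eq:jump} vanishes for all $f,g\in\Dom X^*$.

Take $g\in\mathcal S_+$ and $g_\tau=e^{iU(-\tau)}e^{i\tau D}g$, and let $\tau\to+\infty$. Then $N(g_\tau)=N(g)$, $I_+g_\tau=0$ and $g_\tau-\W e^{i\tau D}g\to0$. Thus $G_\tau=e^{-i\tau\lambda}g_\tau^\sharp$ is bounded in $L^\infty_{\rm loc}$ and tends to $\wh g$ in $L^2$. The lower boundary value of $\langle\Rs(z)\W e^{i\tau D}g,q\rangle$ is $-i\Pi_-(e^{i\tau\lambda}\wh g\,\overline{\wh w})$, which tends to zero in $L^2$. By $(\ast)$, $\mu_{g_\tau}^-\to0$ in $L^2_{\rm loc}$. Since $(X^*+\tau)g_\tau=(xg)_\tau$, we obtain
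$$
 e^{-i\tau\lambda}\mathcal Ng_\tau+\tau G_\tau\to i\partial_\lambda\wh g\quad\text{in }L^1_{\rm loc}.
$$
Write \eqref{eq:jump} for $f$ and $g_\tau$, and multiply by $e^{i\tau\lambda}$. The terms with a factor $\tau$ cancel. The limit is $(\mathcal Nf-i\partial_\lambda f^\sharp)\overline{\wh g}=0$, and $g$ is arbitrary.
\end{proof}

\begin{prop}\label{prop:proper}
The map $\mathscr S^+:H^\rho\to\PP\times H^\rho_+$ is continuous and surjective. If $\mathscr S^+(u^n)$ converges, then $(u^n)$ is precompact in $H^\rho$.
\end{prop}
\begin{proof}
Let $u^n\to u_0$. Norm resolvent convergence and Lemma~\ref{lem:comm} give termwise convergence of the soliton data. Proposition~\ref{prop:wave}(ii) gives $w_n\rightharpoonup w$. The measures $\nu_{u^n}$ converge vaguely, their weighted tails are uniformly small by Lemma~\ref{lem:equi}, and the limit has no atom at zero. By \eqref{eq:decomp}, $\|w_n\|_{H^\rho}\to\|w\|_{H^\rho}$ and $\sum_ja_j^n\to\sum_ja_j$. This proves continuity.

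Suppose now that $\mathscr S^+(u^n)\to(p,w)$. By Lemma~\ref{lem:equi}, $(u^n)$ is bounded in $H^\rho$. By \eqref{eq:decomp}, it suffices to show that $(\varphi_j^n)_n$ and $(\W_ng)_n$ are precompact in $L^2$ when $a_j>0$ and $g\in\mathcal S_+$. These sequences are bounded in $H^{1/2}$. Rellich's theorem in the variable $\xi$ shows that bounded subsets of $H^{1/2}_+\cap\Dom X^*$ are precompact in $L^2$, as in \cite[Lemma~4.1]{PT2}.

The component of $X^*\varphi_j^n$ along $\varphi_j^n$ is $-p_j^n$. Its orthogonal component is bounded by \eqref{eq:eig}, since the spectral gap around $-a_j^n$ stays open. This settles the eigenfunctions.

Put $f_n=\W_ng$ and $\mathcal P_\eta=(1+i\eta X^*)^{-1}$ for $\eta>0$. As an average of the operators $S_\sigma^*$, this is a contraction on $L^2_+$ and $H^{1/2}_+$. Let $\eta_n\to0$ and $e_n=i\eta_n\mathcal P_{\eta_n}f_n$. Then $\|e_n\|_2\to0$, while $X^*e_n=f_n-\mathcal P_{\eta_n}f_n$ is bounded. Hence $I_+e_n\to0$ by \eqref{eq:bdry}. Since $w_n$ converges, Lemma~\ref{lem:density} applies uniformly in $n$, and $(\ast)$ gives $\mu_{e_n}^-\to0$ in $L^2_{\rm loc}$. By \eqref{eq:ode},
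$$
 \langle X^*e_n,f_n\rangle=\frac1{2\pi}\int\Bigl(i\partial_\lambda e_n^\sharp+\frac i{2\pi\lambda}\mu_{e_n}^-\wh w_n\Bigr)\overline{\wh g}\,d\lambda\to0 .
$$
Therefore $\|f_n-\mathcal P_{\eta_n}f_n\|_2^2\le2\Rea\langle X^*e_n,f_n\rangle\to0$. This holds along every subsequence and for every $\eta_n\to0$, so $\mathcal P_\eta f_n\to f_n$ uniformly in $n$ as $\eta\to0$. For fixed $\eta$, the sequence $(\mathcal P_\eta f_n)$ is bounded in $H^{1/2}_+\cap\Dom X^*$. Hence $(f_n)$ is precompact.

It follows that the range is closed. Frank and Read prove that every $\beta\in L^2(0,\infty)$ and every $(\gamma_j)\in\PP$ occur as the scattering coefficient and norming constants of a real $L^2$ potential \cite[Theorem~10.1]{FR}. Pairing the regular part of \cite[(2.4)]{FR} with $\varphi_j$ shows that $\gamma_j=p_j$. Comparing \cite[Theorem~B and (2.7)]{FR} with Theorem~\ref{thm:res} shows that $\wh{w^-}=-i\beta$. Thus the range of $\mathscr S^-$ contains the dense set $\PP\times L^2_+$. By reflection, so does the range of $\mathscr S^+$.
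\end{proof}

\subsection{A Gram identity}
In \cite{FR}, the Jost functions of an $L^2$ potential are recovered from linear equations in which $e^{iU(x)}$ is a parameter. We derive the corresponding linear relation for rough potentials by a different argument.

Let $u^l\in H^\rho$ be finitely many potentials with $\mathscr S^+(u^l)=(p,\theta_lw)$ and $|\theta_l|=1$. We index their objects by $l$. The unitary maps
$$
 Z_l:L^2_+\to\ell^2\oplus L^2_+,\qquad Z_lf=\bigl((\langle f,\varphi_j^l\rangle)_j,\ \bar\theta_l\W_l^*f\bigr),
$$
send all the $L_l$ to one operator $\mathsf L$, and all the $q_l$ to one vector $\mathsf q$ in its scale. For $\Ima\zeta\ge0$, let $\wh k_\zeta(\xi)=e^{-i\bar\zeta\xi}\one_{\xi>0}$. Then $k_\zeta\in H^{-1-\rho}_+$, and $\langle f,k_\zeta\rangle=f(\zeta)$ for $f\in H^{1+\rho}_+$. For $x\in\R$ and large $\kappa$, put
$$
 A_l(x)=\theta_le^{iU_l(x)},\qquad m_l(x,\kappa)=1+\bigl((L_l+\kappa)^{-1}q_l\bigr)(x).
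$$

\begin{lemma}\label{lem:gram}
For all indices $l,l'$, all $x\in\R$ and all large $\kappa$,
\begin{equation}\label{eq:gram}
 2\pi\kappa\,\bigl\langle(\mathsf L+\kappa)^{-2}Z_lk_x,Z_{l'}k_x\bigr\rangle
 =\overline{m_l}\,m_{l'}-1+\overline{A_l}\,A_{l'} .
\end{equation}
\end{lemma}
\begin{proof}
Put $Z=Z_{l'}^*Z_l$ and, for $f,g\in\Dom X^*$,
$$
 \omega(f,g)=\langle ZX^*f,g\rangle-\langle Zf,X^*g\rangle+\tfrac i{2\pi}I_+f\,\overline{I_+g}.
$$
By \eqref{eq:comm}, both $\omega(\Rs_l(z)f,g)$ and $\omega(f,\Rs_{l'}(\bar z)g)$ are equal to
$$
 E(z)=\langle Z\Rs_lX^*f,g\rangle-\langle Z\Rs_lf,X^*g\rangle-i\langle Z\Rs_l^2f,g\rangle
 -\frac i{2\pi z}\mu_f(z)\overline{\mu_g(\bar z)},
$$
where $\mu_f$ is formed with $u^l$ and $\mu_g$ with $u^{l'}$. We first show that $zE(z)$ is constant.

The jump of $E$ across $(0,\infty)$ is $i\bar\theta_l\theta_{l'}$ times \eqref{eq:jump}, with each of $f$ and $g$ referred to its own potential. It vanishes by Lemma~\ref{lem:ode} and the product rule. So $E$ extends holomorphically across $(0,\infty)$.

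At $-a_j$, the function $E$ has at most a simple pole. Let $P$ and $P'$ be the two eigenprojections. The residue is $-\omega(Pf,g)=-\omega(f,P'g)$, and hence equals $-\omega(Pf,P'g)$. By \eqref{eq:eig}, this is a multiple of $\omega(\varphi_j^l,\varphi_j^{l'})=-p_j+\bar p_j+i/a_j=0$.

Thus $E$ is holomorphic on $\C\setminus\{0\}$, with $|E(z)|\lesssim(|z|+|z|^{-1})^C|\Ima z|^{-2}$. The mean value inequality for $|E|^{1/4}$ shows that $E$ is a Laurent polynomial. Along the imaginary axis, $E(z)\to0$ at infinity. Moreover $z\Rs(z)\to0$ strongly as $z\to0$ along that axis, for either potential, because zero is not an eigenvalue. Hence $z^3E(z)\to0$, and $E(z)=c_1z^{-1}+c_2z^{-2}$ with
$$
 2\pi|c_2|=\lim_{\eta\downarrow0}\eta\,|\mu_f(\pm i\eta)\,\mu_g(\mp i\eta)|
$$
for both signs. Multiply these two limits and regroup the factors:
$$
 4\pi^2|c_2|^2=\lim_{\eta\downarrow0}\bigl(\eta|\mu_f(i\eta)\mu_f(-i\eta)|\bigr)\bigl(\eta|\mu_g(i\eta)\mu_g(-i\eta)|\bigr).
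$$
Each factor now involves one potential, and tends to zero by \eqref{eq:W}. So $c_2=0$.

Take $z=-\kappa$ and $f=g=k_{x+iy}$, for which $X^*f=(x-iy)f$ and $I_+f=1$. The first two terms of $E$ add up to $O(y\|k_{x+iy}\|_{H^{-1/2}}^2)=O(y\log(1/y))$. Letting $y\to0$, we find that the left side of \eqref{eq:gram} minus $\overline{m_l}m_{l'}$ is independent of $\kappa$.

It remains to let $\kappa\to\infty$. Since $\|k_x\|_{H^{-1-\rho}_\kappa}\asymp\kappa^{-1/2-\rho}$, we have $m_l\to1$. Proposition~\ref{prop:known}(i), duality and the resolvent identity give
$$
 \bigl\|\bigl[(L_l+\kappa)^{-1}-(D+\kappa)^{-1}\bigr]k_x\bigr\|_{H^{-\rho}_\kappa}\lesssim\kappa^{-1-2\rho}.
$$
So $\sqrt\kappa(L_l+\kappa)^{-1}k_x=g_\kappa+O(\kappa^{-1/2-\rho})$ in $L^2$, with $g_\kappa$ as in Proposition~\ref{prop:wave}(iii). That proposition gives $Z_lg_\kappa-(0,\overline{A_l(x)}g_\kappa)\to0$. As $2\pi\|g_\kappa\|_2^2=1$, the left side of \eqref{eq:gram} tends to $\overline{A_l}A_{l'}$.
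\end{proof}

\begin{lemma}\label{lem:linear}
Fix $x\in\R$. If $\sum c_l=\sum c_lA_l(x)=0$, then $\sum\bar c_lZ_lk_x=0$.
\end{lemma}
\begin{proof}
Call this vector $h$. By \eqref{eq:gram},
$$
 2\pi\kappa\|(\mathsf L+\kappa)^{-1}h\|^2=\Bigl|\sum c_lm_l\Bigr|^2=|\langle(\mathsf L+\kappa)^{-1}\mathsf q,h\rangle|^2
 \le\|(\mathsf L+\kappa)^\rho\mathsf q\|^2\|(\mathsf L+\kappa)^{-1-\rho}h\|^2 .
$$
The first equality shows that $Y(\kappa)=\sup_{\kappa'\ge\kappa}\kappa'\|(\mathsf L+\kappa')^{-1}h\|^2$ is finite. By the spectral theorem,
$$
 \|(\mathsf L+\kappa)^{-1-\rho}h\|^2=C_\rho\int_0^\infty r^{-1-2\rho}\|(\mathsf L+\kappa+r)^{-1}h\|^2\,dr\lesssim\kappa^{-1-2\rho}Y(\kappa).
$$
Thus $Y(\kappa)\le C\kappa^{-1-2\rho}Y(\kappa)$. For large $\kappa$ this forces $Y(\kappa)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inv}: the scattering data as global coordinates}
\begin{proof}
We first prove injectivity on $H^\rho$. Suppose that $u^1$ and $u^2$ both have data $(p,w)$. By Proposition~\ref{prop:proper}, there is a potential $u^3$ with data $(p,-w)$. Take $\theta_1=\theta_2=1$ and $\theta_3=-1$. At each $x$, Lemma~\ref{lem:linear} applies with
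$$
 (c_1,c_2,c_3)=(A_2-A_3,\ A_3-A_1,\ A_1-A_2).
$$
Pairing with $\kappa(\mathsf L+\kappa)^{-1}\mathsf q$ gives $\sum c_l\,\kappa(L_l+\kappa)^{-1}q_l=0$ on $\R$. The $c_l$ multiply $H^\rho$, and $\kappa(L_l+\kappa)^{-1}q_l\to q_l$ in $H^\rho$ as $\kappa\to\infty$. Hence $\sum c_lq_l=0$, that is,
\begin{equation}\label{eq:three}
 (A_1-A_3)(q_1-q_2)=(A_1-A_2)(q_1-q_3).
\end{equation}
The function $A_1-A_3$ equals $2$ at the origin, so it is invertible in $H^{1+\rho}$ near that point. Put $d=A_1-A_2$. Then $d(0)=0$ and $d'=iu^1d+2iA_2\Rea(q_1-q_2)$. By \eqref{eq:three}, near the origin,
$$
 d'=Y_1d+Y_2\bar d\qquad\text{with }Y_1,Y_2\in H^\rho .
$$

Let $I$ be a short interval centered at zero. Since $|\rho|<\frac12$, multiplication by $\one_I$ is bounded on $H^\rho$ uniformly in $I$, and tends strongly to zero as $|I|\to0$. Fix a cutoff $\chi$ equal to one near zero, and put $d_I=\chi\int_0^x\one_Id'$. Then $d_I=d$ on $I$ and $\|d_I\|_{H^{1+\rho}}\lesssim\|\one_Id'\|_{H^\rho}$. Moreover $\one_Id'=(\one_IY_1)d_I+(\one_IY_2)\overline{d_I}$, as one sees by approximating $Y_1$ and $Y_2$ by smooth functions. Therefore
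$$
 \|\one_Id'\|_{H^\rho}\lesssim\bigl(\|\one_IY_1\|_{H^\rho}+\|\one_IY_2\|_{H^\rho}\bigr)\|\one_Id'\|_{H^\rho}.
$$
For short $I$ this gives $d=0$ on $I$. By \eqref{eq:three}, $q_1-q_2$ vanishes near the origin. Its mollifications are Hardy functions vanishing on an interval, so they vanish identically. Thus $u^1=u^2$.

Together with Proposition~\ref{prop:proper}, this proves the theorem for $s=\rho$. For $s>\rho$, the bijection restricts to $H^s$ because $u_0\in H^s$ if and only if $w\in H^s_+$. A sequence converges in $H^s$ if and only if it converges in $H^\rho$ and is bounded and equicontinuous in $H^s$. By Lemma~\ref{lem:equi} and \eqref{eq:decomp}, a sequence of potentials converging in $H^\rho$ has the last two properties if and only if its radiation profiles do. This completes the proof.
\end{proof}

\end{document}
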